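# The critical point and critical exponents of a Poisson graph with degrees bounded by two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join consecutive points of a Poisson process on the line independently with probability $p$, and connect the ends of the resulting paths by the stable matching. We prove that this graph, whose degrees are at most two, has an infinite component if and only if $p>1/2$. Equivalently, in Holroyd's two-color coalescence process with exponential interval lengths, the color with the larger mean wins, however small its advantage. This follows from a general criterion in terms of renewal densities. We also show that the percolation probability is $(2p-1)^{\sigma/\lambda+o(1)}$ as $p\downarrow1/2$. Here $\sigma\approx0.175$ and $\lambda\approx0.399$ are the persistence and bias exponents found by Bray, Derrida and Godrèche for one-dimensional coarsening.

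## 1. Introduction

Percolation in nearest neighbor graphs on Poisson processes goes back to Häggström and Meester [10] and Balister and Bollobás [1]. Graphs with degrees bounded by two are the borderline case, since their infinite components can only be paths. Jahnel and Tóbiás [12] showed that there is no infinite path if points are joined whenever they are mutually among each other's two nearest neighbors.

The situation changes if points with spare capacity keep looking for partners. Repeatedly joining mutually nearest available points produces the *stable matching* [11] and the stable multi-matchings of Deijfen, Häggström and Holroyd [5]. These graphs are not monotone in the point configuration. Deijfen, Holroyd and Peres [6] gave strong Monte Carlo evidence that the one with all degrees equal to two percolates on the line.

On the line, stable matchings are governed by a coarsening process. Color $\mathbb R$ with alternating red and blue intervals of independent lengths, and repeatedly recolor any interval that is shorter than both of its neighbors. In 2010, Holroyd asked for natural conditions under which one color takes over. Balister, Bollobás, Lee and Narayanan [2] showed that a larger mean does not suffice. They gave high-confidence results indicating that stochastic domination does not suffice either, and that winning is not transitive.

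The positive results of [2] require a large initial advantage. For instance, take red length $1$ and blue lengths uniform on $[0,1+a]$. They decide the winner for $a\le0.1216$ and for $a\ge6.048$, and note that they cannot exclude infinitely many changes of the winner in between. To our knowledge, the transition has not been located for any nontrivial family of laws.

When both colors have the same law, the process is a classical solvable model of domain growth [14], with a rigorous theory [7, 9]. Bray, Derrida and Godrèche [4] computed its persistence exponent. Bray and Derrida [3] found by linearization that an infinitesimal bias grows like a power of time. Linearization does not decide the fate of a positive bias, since the process eventually leaves the linear regime.

In this paper we find a monotone structure in the nonlinear dynamics. It concerns renewal densities instead of interval lengths: a certain chain of inequalities between them is preserved for all times. This gives an answer to Holroyd's question that applies to arbitrarily small advantages. For the graph in the abstract it yields the exact critical point and two critical exponents. We do not settle the conjecture of [6], and Section 5 explains the obstacle.

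Section 2 contains the model and the results. Section 3 determines the critical point, Section 4 the exponents, and Section 5 is devoted to examples and limitations.

## 2. Model definition and main results

Let $f^R,f^B$ be continuous, strictly positive probability densities on $[0,\infty)$ with finite second moments and means $\mu_R,\mu_B$. Consider the stationary coloring of $\mathbb R$ by alternating red and blue intervals, whose lengths are independent with these densities. The endpoints of the intervals are called *walls*.

In the *coalescence process*, an interval whose current length is $t$ is recolored at time $t$. It merges with its two neighbors, and its two walls are matched and disappear. This is well defined. Indeed, a wall between two initial intervals longer than $t$ survives until time $t$, such walls cut the line into finite pieces, and almost surely all distances between walls are distinct.

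Walls are matched when they are mutually nearest among the remaining ones, so the result is their stable matching. A color *wins* if almost surely every point eventually keeps that color. By [2, Proposition 2.1], the outcome does not depend on the order of the recolorings, so this is the notion in Holroyd's question.

Now let $\dots<X_0<X_1<\dots$ be a Poisson process of intensity one, with i.i.d. Bernoulli marks $P_i$ of parameter $p\in(0,1)$.

**Definition 2.1.** The graph $g_p$ is built in two steps. First, join $X_i$ to $X_{i+1}$ whenever $P_i=1$. Second, add the edges of the stable matching of the vertices that now have degree one. An edge drawn twice is counted once.

Color $(X_i,X_{i+1})$ red if $P_i=1$ and blue otherwise. The walls are the vertices of degree one after the first step. Red and blue lengths are exponential with rates $1-p$ and $p$, respectively.

**Theorem 2.2.** *Almost surely, $g_p$ has an infinite component if $p>1/2$, and has none if $p\le1/2$. In the associated coalescence process, red wins if $p>1/2$ and blue wins if $p<1/2$.*

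For general densities, put $n=1/(\mu_R+\mu_B)$ and
$$V=\sum_{k\ge1}(f^R*f^B)^{*k},\qquad U^R=f^R+f^R*V,\qquad U^B=f^B+f^B*V .$$
Given that a red interval starts at $0$, red intervals end at $x$ with intensity $U^R(x)$ and start at $x$ with intensity $V(x)$. The same holds for blue.

**Theorem 2.3.** *Assume that $\mu_R>\mu_B$ and*
$$V(x)\le n\le U^R(x)\le U^B(x)\qquad\text{for all }x>0. \tag{2.1}$$
*Then red wins, and the distance from a typical wall to its partner has finite mean.*

To describe the critical behavior, we introduce three quantities.

- $\theta(p)$ is the probability that the origin lies under an edge of the first step that belongs to an infinite component.
- $\xi(p)$ is the first time at which red covers three quarters of the line.
- $m(p)$ is the mean distance from a typical wall to its partner.

Let $\gamma$ be Euler's constant and $E(z)=\int_1^\infty e^{-zx}\,dx/x$. We will see that each of the equations
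$$\int_0^\infty z^{\lambda-1}\big(\sinh E(z)-e^{-z}\cosh E(z)\big)\,dz=0, \tag{2.2}$$
$$\int_0^\infty z^{-\sigma-1}\Big(1-4e^{\gamma}ze^{-z}\cosh^2\tfrac{E(z)}2\Big)\,dz=0 \tag{2.3}$$
has exactly one solution in $(0,1)$. These are the exponents $\lambda\approx0.399$ of [3] and $\sigma\approx0.175$ of [4]. The numerical values play no role in the proofs.

**Theorem 2.4.** *As $p\downarrow1/2$,*
$$\theta(p)=(2p-1)^{\sigma/\lambda+o(1)},\qquad \xi(p)=(2p-1)^{-1/\lambda+o(1)},\qquad m(p)\sim\frac{e^{-\gamma}}{\lambda}\log\frac1{2p-1}.$$

## 3. Proof of Theorems 2.2 and 2.3

We first show that the coloring remains an alternating renewal process and derive its evolution equations. We then prove that (2.1) is preserved, which implies that blue intervals always disappear at least as fast as red ones. Finally, moment estimates turn this inequality into the extinction of blue.

Let $n(t)$ be the intensity of red intervals at time $t$, which equals that of blue intervals. Let $F(t)$ be the probability that the origin is blue at time $t$, and put
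$$\nu(t)=t\,n(t),\qquad M(t)=1-2F(t).$$
All intervals have length at least $t$, so $\nu\le\min\{F,1-F\}$.

**Proposition 3.1.** *Assume (2.1). Then $F$ is nonincreasing, and the following hold.*

*(i) For every $\kappa>0$ there are $c,C\in(0,\infty)$, depending only on $\kappa$, with the following property. If $M(T)\ge\kappa$ and $\nu(T)\ge\kappa$, then $T^*=\inf\{t\ge T:F(t)\le\kappa\}$ satisfies $T^*\le CT$, and $\nu\ge c$ on $[T,T^*]$.*

*(ii) If $t>0$ and $F(t)\le1/36$, then $\int_t^\infty n(r)\,dr\le2F(t)$, and the origin is red throughout $[t,\infty)$ with probability at least $1-2F(t)$.*

Let us first deduce the two theorems.

*Proof of Theorem 2.3.* We have $M(1)\ge M(0)>0$ and $\nu(1)>0$. Part (i) with arbitrarily small $\kappa$ gives $F(t)\to0$, and part (ii) then gives $\int_0^\infty n<\infty$. A typical wall survives until time $t$ with probability $n(t)/n(0)$, so the distance to its partner has finite mean.

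Every recoloring removes two walls. The expected number of recolorings of the origin is therefore $\int_0^\infty t\,(-dn(t))\le\int_0^\infty n<\infty$. So the origin has a final color, which is red because $F(t)\to0$. By stationarity the same holds for all rational points, hence for all initial intervals. ∎

*Proof of Theorem 2.2.* For the exponential lengths of $g_p$, Laplace inversion gives $n=p(1-p)$ and
$$V(x)=n(1-e^{-x}),\qquad U^R(x)=n+(1-p)^2e^{-x},\qquad U^B(x)=n+p^2e^{-x}. \tag{3.1}$$
By Theorem 2.3, red wins if $p>1/2$. By symmetry, blue wins if $p<1/2$.

Insert each matching edge at the time given by its length. By induction, every current red interval is spanned by a path joining its two walls, and all other components are finite and receive no further edges. Indeed, recoloring a blue interval joins two such paths, and recoloring a red interval closes its path. Thus an edge of the first step lies in an infinite component exactly when it is never recolored. If red wins, the path spanning the interval of the origin eventually grows forever. If blue wins, all components are finite.

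Let $p=1/2$, and suppose that with positive probability some red interval is never recolored. By ergodicity and symmetry, almost surely there are both red and blue intervals that are never recolored. One of the finitely many walls between two such intervals survives forever. This contradicts $n(t)\le1/(2t)\to0$. ∎

It remains to prove Proposition 3.1. The following lemma is known in closely related forms [3, 4, 7]. We include a proof for our setting. Densities at time $t$ are understood to vanish on $(-\infty,t)$.

**Lemma 3.2.** *At time $t$ the coloring is a stationary alternating renewal process. Its densities $f^R_t(x),f^B_t(x)$ are continuous on $\{x\ge t\}$, and their second moments are locally bounded in $t$. Put*
$$\rho(t)=f^R_t(t),\qquad\beta(t)=f^B_t(t),\qquad y=\beta-\rho.$$
*Then, for $x>t$,*
$$\begin{aligned}\partial_tf^B_t(x)&=y f^B_t(x)+\rho\,(f^B_t*f^B_t)(x-t),\\ \partial_tf^R_t(x)&=-y f^R_t(x)+\beta\,(f^R_t*f^R_t)(x-t).\end{aligned} \tag{3.2}$$

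*Proof.* Consider a finite alternating sequence of intervals that starts and ends with the same color. Repeatedly merge its shortest interval with the two neighbors. Call the sequence a *$t$-block* if this reduces it to a single interval, with the shortest interval at every step being interior and of length at most $t$. Weight each sequence by the product of the initial densities of its lengths. Let $h^R_t,h^B_t$ be the resulting densities of the total length of red and blue $t$-blocks, restricted to $[t,\infty)$, and let $Z_R,Z_B$ be their masses. These densities are bounded by $U^R,U^B$, hence locally bounded.

Suppose a half-infinite sequence is a concatenation of $t$-blocks longer than $t$. Then the dynamics runs separately inside these blocks until time $t$, so the decomposition is unique. Let $d_R,d_B$ be the probabilities of this event when the first interval is red, respectively blue. A wall survives until time $t$ exactly when the event occurs on both of its sides. In particular $d_R,d_B>0$.

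Splitting off the first block gives $d_R=Z_Rd_B$ and $d_B=Z_Bd_R$, so $Z_RZ_B=1$. Splitting off finitely many blocks shows that, given the survival of a wall, the intervals at time $t$ are independent with densities $f^R_t=h^R_t/Z_R$ and $f^B_t=h^B_t/Z_B$.

A blue block whose last merger occurs at time $r$ consists of a red block of length $r$ between two blue $r$-blocks longer than $r$. Every such triple arises in this way. Hence
$$h^B_t(x)=f^B(x)+\int_0^th^R_r(r)\,(h^B_r*h^B_r)(x-r)\,dr,\qquad x\ge t, \tag{3.3}$$
and likewise for red. This gives continuity.

The masses are locally bounded, because $Z_RZ_B=1$, $Z_R\ge\int_t^\infty f^R$ and $Z_B\ge\int_t^\infty f^B$. Integrate (3.3) against $\min\{x,N\}^2$, apply Gronwall's lemma and let $N\to\infty$. This bounds the second moments. Finally, (3.3) gives $Z_B'=-\beta Z_B+\rho Z_RZ_B^2=-yZ_B$, and (3.2) follows. ∎

From now on $\mu_R,\mu_B$ denote the means at time $t$. Write $R=R_t(s)$ and $B=B_t(s)$ for the Laplace transforms of $f^R_t$ and $f^B_t$, and let $u=e^{-st}$. Including the boundary term at $x=t$, equation (3.2) becomes
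$$\partial_tB=yB-\beta u+\rho uB^2,\qquad\partial_tR=-yR-\rho u+\beta uR^2. \tag{3.4}$$
Taking first moments gives $\mu_B'=(\beta+\rho)\mu_B-ty$ and $\mu_R'=(\beta+\rho)\mu_R+ty$. Since $n=1/(\mu_R+\mu_B)$ and $F=n\mu_B$, we obtain
$$n'=-(\beta+\rho)n,\qquad M'=2\nu y,\qquad(F-\nu)'=2\rho\nu-n. \tag{3.5}$$

Let $U^R_t,U^B_t,V_t$ be the renewal densities at time $t$, and put
$$W_t=U^B_t-U^R_t,\qquad J_t(x)=U^B_t(x)+U^R_t(x)-2V_t(x-t).$$
The next lemma is the key step.

**Lemma 3.3.** *Assume (2.1). Then $V_t\le n(t)$ everywhere, and $n(t)\le U^R_t(x)\le U^B_t(x)$ for $x>t$. Moreover,*
$$y(x)=W_0(x)+\int_0^xy(t)J_t(x)\,dt, \tag{3.6}$$
*and for $x>t$ we have $J_t(x)\ge0$ and $0\le W_t(x)\le y(x)$.*

*Proof.* The transforms of $U^B_t,U^R_t,V_t$ are $B/(1-RB)$, $R/(1-RB)$ and $RB/(1-RB)$. From (3.4),
$$\partial_tB+B^2\partial_tR=yB(1-RB)-\beta u(1-R^2B^2),\qquad\partial_t(RB)=-u(\beta R+\rho B)(1-RB).$$
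The first identity also has a red counterpart. Divide by $(1-RB)^2$ and invert the transforms. For $x>t$, this gives the linear system
$$\begin{aligned}\partial_tU^B_t(x)&=yU^B_t(x)-2\beta V_t(x-t),\\ \partial_tU^R_t(x)&=-yU^R_t(x)-2\rho V_t(x-t),\\ \partial_tV_t(x)&=-\beta U^R_t(x-t)-\rho U^B_t(x-t).\end{aligned} \tag{3.7}$$
By (3.5), the triple $(n,n,n)$ solves the same system. Therefore $e^B=U^B-n$, $e^R=U^R-n$ and $e^V=n-V$ satisfy
$$\begin{aligned}\partial_te^B_t(x)&=ye^B_t(x)+2\beta e^V_t(x-t),&&x>t,\\ \partial_te^R_t(x)&=-ye^R_t(x)+2\rho e^V_t(x-t),&&x>t,\\ \partial_te^V_t(x)&=\beta e^R_t(x-t)+\rho e^B_t(x-t),&&x>2t.\end{aligned}$$
For $x\le2t$ we have $e^V_t(x)=n(t)>0$, because a red and a blue interval together are longer than $2t$. The last equation only involves $e^R,e^B$ at arguments larger than $t$. So the system is closed, and all couplings between different unknowns are nonnegative.

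Fix $x_0$. Let $N(t)$ be the supremum of the negative parts of the three functions over their stated ranges, restricted to $x\le x_0$. It is bounded, and $N(0)=0$ by (2.1). Removing the diagonal terms by integrating factors gives $N(t)\le C\int_0^tN$ for $t<x_0$. Thus $N=0$. In particular,
$$J_t(x)=e^B_t(x)+e^R_t(x)+2e^V_t(x-t)\ge0\qquad\text{for }x>t.$$

Subtracting the first two lines of (3.7) gives $\partial_tW_t(x)=y(t)J_t(x)$. Also $W_x(x)=y(x)$, since $U^B_t=f^B_t$ and $U^R_t=f^R_t$ on $[t,3t]$. This proves (3.6). It is a Volterra equation with nonnegative source and nonnegative, locally bounded kernel, so $y\ge0$. Consequently $W_t(x)$ increases from $W_0(x)\ge0$ to $y(x)$ as $t$ runs from $0$ to $x$. ∎

These signs imply moment bounds that are uniform in time.

**Lemma 3.4.** *Assume (2.1), and let $\ell_R,\ell_B$ be independent with densities $f^R_t,f^B_t$. Then*
$$\mathbb E(\ell_R+\ell_B)^2\le\frac2{n^2},\qquad\mathbb P(\ell_R\le x)\le F+n\,(x-2t)\quad\text{for }x\ge t, \tag{3.8}$$
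$$\int_t^\infty W_t=M,\qquad\int_t^\infty xW_t(x)\,dx\le\frac1n,\qquad\int_t^\infty J_t=1+2\nu. \tag{3.9}$$

*Proof.* Put $q=n^2\,\mathbb E(\ell_R+\ell_B)^2/2$. As $s\downarrow0$ we have $1/(1-RB)=n/s+q+o(1)$. By Lemma 3.3 and monotone convergence,
$$\int_0^\infty e^V_t=1-q,\qquad\int_t^\infty e^B_t=q-F+\nu,\qquad\int_t^\infty e^R_t=q-1+F+\nu.$$
This gives the two equalities in (3.9). The first integral is at least $2\nu$. Hence $q\le1$ and $\int_t^\infty e^R_t\le F-\nu$, and (3.8) follows because $f^R_t\le U^R_t$. Expanding $(B-R)/(1-RB)$ to first order in $s$ gives
$$\int_t^\infty xW_t(x)\,dx=\frac n2\big(\mathbb E\ell_R^2-\mathbb E\ell_B^2\big)-\frac{qM}n\le\frac qn\le\frac1n.\qquad∎$$

*Proof of Proposition 3.1.* Since $y\ge0$, (3.5) shows that $F$ is nonincreasing. By (3.9), $F\le1/2$.

(i) We may assume $T^*>T$, so that $F\ge\kappa$ on $[T,T^*]$. We first claim that, with $c_1=\kappa^2/(2\cdot4^7)$,
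$$n(r)\ge c_1n(t)\qquad\text{whenever }T\le t\le r\le\min\{T^*,1/(4n(t))\}. \tag{3.10}$$
For $v\in[t,r]$ let $G(v)=\int_r^\infty f^R_v$. By (3.2), $G'\ge-yG+\beta G=\rho G$. By (3.8), $G(t)\ge1/4$. Hence $\int_t^r\rho\le\log4$.

Next, (3.4) and (3.5) show that $S=n\,\mathbb E\ell_B^2$ satisfies, at time $v$,
$$S'=n\big(-\beta v^2+\rho\,(2\mu_B^2+4v\mu_B+v^2)\big)\le7\rho S.$$
Together with (3.8), this gives $S(r)\le2\cdot4^7/n(t)$. Since $\kappa^2\le F(r)^2\le n(r)S(r)$, the claim follows.

Now put $a=\min\{\kappa,c_1/4\}$, and suppose that $\nu(r)<a$ for some $r\in[T,T^*]$. Let $t\in[T,r)$ be the last time before $r$ with $\nu(t)=a$. The time $r_1=1/(4n(t))$ is larger than $t$. If $r_1\le r$, then (3.10) gives $\nu(r_1)\ge c_1/4\ge a$, contrary to the choice of $t$. So $r<r_1$, and (3.10) gives $\nu(r)\ge c_1a$. Thus $\nu\ge c:=c_1a$ on $[T,T^*]$.

Let $\Lambda=2/(c\kappa)$ and $[t,\Lambda t]\subset[T,T^*]$. By Lemma 3.3, (3.9) and Markov's inequality,
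$$\int_t^{\Lambda t}y\ge\int_t^{\Lambda t}W_t\ge M(t)-\frac1{\Lambda\nu(t)}\ge\frac\kappa2.$$
By (3.5), $M$ increases by at least $c\kappa$ on this interval. Since $M\le1$, we get $T^*\le\Lambda^{1+1/(c\kappa)}T$.

(ii) Let $t_j=3^jt$. Intervals created after time $t_j$ are longer than $t_{j+1}$. So for $r\in[t_j,t_{j+1}]$, (3.2) and (3.5) show that $v\mapsto n(v)f^R_v(r)$ is nonincreasing on $[t_j,r]$. Hence $n(r)\rho(r)\le n(t_j)f^R_{t_j}(r)$. By (3.8) and $\nu\le F$,
$$\int_{t_j}^{t_{j+1}}\rho\nu\le3\nu(t_j)\big(F(t_j)+\nu(t_j)\big)\le\frac{\nu(t_j)}6. \tag{3.11}$$
Since $n$ is nonincreasing, $\nu(t_j)\le\frac32\int_{t_{j-1}}^{t_j}n$ for $j\ge1$. Integrating the last equation in (3.5) yields
$$\int_t^{t_k}n\le F(t)-\nu(t)+\frac13\sum_{j<k}\nu(t_j)\le F(t)+\frac12\int_t^{t_k}n.$$
Thus $\int_t^\infty n\le2F(t)$ and $\sum_j\nu(t_j)\le4F(t)$. The expected number of changes of the origin from red to blue after time $t$ is $\int_t^\infty\rho\nu$. By (3.11) this is at most $F(t)$, which proves the last assertion. ∎

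## 4. Proof of Theorem 2.4

Put $\varepsilon=2p-1\in(0,1/2]$ and
$$L(t)=\int_0^ty,\qquad T_\delta=\inf\{t:L(t)=\delta\},\qquad t_\delta=2\log(1/\delta).$$
Until time $T_\delta$ the process stays close to the symmetric self-similar one. During this period we determine the growth of $L$ and the probability that the origin stays red. Proposition 3.1 then handles the remaining time.

We always choose $\delta\le1/10$ small first and let $\varepsilon\downarrow0$ afterwards. No constant depends on $\varepsilon$. Note that $T_\delta<\infty$, because $M'\le y$ and $M(t)\to1$.

**Proposition 4.1.** *Equation (2.2) has a unique solution $\lambda\in(0,1)$. If $0<\lambda_-<\lambda<\lambda_+<1$ and $\delta$ is small enough, then for all small $\varepsilon$,*
$$c_\delta\,\varepsilon^{-1/\lambda_+}\le T_\delta\le C_\delta\,\varepsilon^{-1/\lambda_-}.$$
*Moreover, $\nu=e^{-\gamma}/4+O(\delta)$ on $[t_\delta,T_\delta]$ and $M(T_\delta)\ge\delta/10$.*

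**Proposition 4.2.** *Equation (2.3) has a unique solution $\sigma\in(0,1)$. If $\eta>0$ and $\delta$ is small enough, then for all small $\varepsilon$,*
$$c_\delta T_\delta^{-\sigma-\eta}\le\theta(p)\le C_\delta T_\delta^{-\sigma+\eta}.$$

*Proof of Theorem 2.4.* The two propositions give the statement on $\theta$. Proposition 3.1(i), applied with $T=T_\delta$ and $\kappa=\delta/10$, provides a time $T^*$ with
$$T_\delta\le T^*\le C_\delta T_\delta,\qquad\nu(T^*)\ge c_\delta,\qquad F(T^*)\le1/36. \tag{4.1}$$
Since $M(T_\delta)\le\varepsilon+\delta<1/2$, we have $T_\delta\le\xi(p)\le T^*$. This gives the statement on $\xi$. Finally, by (4.1) and Proposition 3.1(ii),
$$p(1-p)\,m(p)=\int_0^\infty n=\big(e^{-\gamma}/4+O(\delta)\big)\log T_\delta+O_\delta(1).\qquad∎$$

Both propositions rest on the following comparison with the symmetric process. It uses the $\operatorname{artanh}$ transform, which linearizes the symmetric case [9].

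**Lemma 4.3.** *For $1\le t\le T_\delta$ and uniformly in $z>0$,*
$$\operatorname{artanh}R_t(z/t)=\tfrac12E(z)+O(\delta+e^{-t/2}),\qquad\log\frac{\mu_R(t)}{2e^\gamma t}=O(\delta+e^{-t/2}),$$
*and likewise for blue. For $0\le r\le t\le T_\delta$ we have $\mu_R(t)\le C(1+t)$ and*
$$\Big|\int_r^t\beta-\int_r^t\frac{1-e^{-2px}}{2x}\,dx\Big|\le\delta. \tag{4.2}$$

*Proof.* By (3.4),
$$\partial_t\operatorname{artanh}B=-\beta u+y\sum_{k\ge1}\big(B^{2k-1}-uB^{2k}\big).$$
Let $S_k$ be the partial sums of i.i.d. variables with density $f^B_t$. The series is the transform of a signed measure with distribution function $\sum_k\mathbb P(S_{2k-1}\le x<S_{2k}+t)$. This function takes values in $[0,1]$, because $S_{2k}+t\le S_{2k+1}$.

Let $\varphi_t$ be the distribution function of the measure with transform $\operatorname{artanh}B_t$. Integrating in time, we obtain
$$0\le\varphi_t(x)-\varphi_0(x)+\int_0^t\beta\le L(t)\qquad\text{for }x\ge t.$$
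Here $\varphi_t=0$ on $[0,t]$. Also $\varphi_0'(x)=(1-e^{-2px})/(2x)$, since $\operatorname{artanh}B_0(s)=\frac12\log(1+2p/s)$. Taking $x=t$ gives (4.2). It follows that $|\varphi_t(x)-\varphi_0(x)+\varphi_0(t)|\le\delta$ for $x\ge t$, and hence
$$\Big|\operatorname{artanh}B_t(s)-\int_t^\infty e^{-sx}\,\frac{1-e^{-2px}}{2x}\,dx\Big|\le\delta .$$
As $s\downarrow0$ we have $\operatorname{artanh}B_t(s)=\frac12\log\frac{2}{s\mu_B}+o(1)$ and $E(s)=-\log s-\gamma+o(1)$. This gives the bounds on the mean. For red, replace $(\beta,y,p)$ by $(\rho,-y,1-p)$. ∎

*Proof of Proposition 4.1.* By (3.1), $W_0(x)=\varepsilon e^{-x}$. By (3.7), $U^B_t\le e^{L(t)}U^B_0$ and $U^R_t\le U^R_0$, so $J_t\le3$ for $t\le T_\delta$. Thus (3.6) gives $y\le\varepsilon+3L$, and
$$L(t)\le\varepsilon te^{3t}\qquad\text{for }t\le T_\delta. \tag{4.3}$$
In particular $T_\delta\to\infty$ as $\varepsilon\downarrow0$. Lemma 4.3 gives the claim on $\nu$. Since $e^{-\gamma}/4>1/10$, (3.5) gives $M(T_\delta)\ge(\delta-L(t_\delta))/5\ge\delta/10$.

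For $v\ge1$ put $K_t(v)=\int_t^{vt}J_t$. By Lemma 3.3, this is the distribution function of a positive measure, and its mass is $1+2\nu$ by (3.9). Let $\delta\downarrow0$ with $t\in[t_\delta,T_\delta]$. By Lemma 4.3, the Laplace transform of this measure converges to
$$\sinh E(z)-e^{-z}\big(\cosh E(z)-1\big).$$
The mass converges to $1+e^{-\gamma}/2$, which is the limit of this expression at $z=0$. So the measures converge weakly to a positive measure $dK$ on $[1,\infty)$ of that mass.

Expanding in powers of $E$ shows that $K$ is continuous and that $K(v)=\log v$ on $[1,3]$. Hence
$$\sup_v|K_t(v)-K(v)|\le\eta\qquad\text{for }t\in[t_\delta,T_\delta],$$
where $0<\eta=\eta(\delta)\to0$ as $\delta\downarrow0$.

The mass of $dK$ exceeds one, whereas
$$\int v^{-1}dK\le\tfrac23+\tfrac13\big(1+e^{-\gamma}/2-\log3\big)<1.$$
So $\int v^{-\lambda}dK=1$ has a unique solution, and it lies in $(0,1)$. After multiplication by $\Gamma(\lambda)$, this equation is (2.2).

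Integrate (3.6) over $[0,r]$, and use (4.3) for the times before $t_\delta$. For $r\le T_\delta$ we get
$$L(r)\le\varepsilon+\int_0^rK_t(r/t)\,dL(t)\le C_\delta\varepsilon+\eta L(r)+\int L(r/v)\,dK(v).$$
Choose $\delta$ so that $b:=\eta+\int v^{-\lambda_+}dK<1$, and let $N=\sup_{r\le T_\delta}r^{-\lambda_+}L(r)$. Using (4.3) for $r\le1$ and the last display for $r\ge1$, we find that $N$ is finite and $N\le C_\delta\varepsilon+bN$. Thus $\delta=L(T_\delta)\le C_\delta\varepsilon T_\delta^{\lambda_+}$.

For the other bound, put $\tilde L=(L-L(t_\delta))^+$ and $\tilde K=(K-\eta)^+$. Integrating (3.6) over $[t_\delta,r]$ gives
$$\tilde L(r)\ge\varepsilon(e^{-t_\delta}-e^{-r})+\int\tilde L(r/v)\,d\tilde K(v),\qquad t_\delta\le r\le T_\delta.$$
For small $\delta$ there is $\Lambda$ with $\int_1^\Lambda v^{-\lambda_-}d\tilde K\ge1$. The first term shows that $\tilde L(r)\ge c_\delta\varepsilon r^{\lambda_-}$ on $[2t_\delta,2\Lambda t_\delta]$. Since $\tilde K=0$ on $[1,e^\eta]$, the second term extends this bound inductively up to $T_\delta$. Thus $\delta\ge c_\delta\varepsilon T_\delta^{\lambda_-}$. ∎

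For Proposition 4.2 we follow the interval containing the origin. Let $(Y_t)$ be the pure-jump process with independent increments that starts at $0$ and jumps at rate $2\beta(t)$. A jump at time $t$ has size $t+\ell$, where $\ell$ has density $f^R_t$.

**Lemma 4.4.** *For $0\le t_0\le t$, the probability that the origin is red throughout $[t_0,t]$ equals*
$$n(t_0)\int xf^R_{t_0}(x)\,\mathbb P\big(x+Y_r-Y_{t_0}>r\text{ for all }r\in[t_0,t]\big)\,dx.$$

*Proof.* In the proof of Lemma 3.2, multiply the weight of each red $t$-block by the measure of its set of points that are red throughout $[t_0,t]$. Let $\pi_t$ be the resulting length density on $[t,\infty)$. At a merger after time $t_0$, this measure is the sum of those of the two outer blocks. So, as in (3.3), $\partial_t\pi_t(x)=2\beta\,(\pi_t*f^R_t)(x-t)$.

The probability in question is the mass of $Q_t=n\pi_t/Z_R$. Since $(n/Z_R)'=-2\beta n/Z_R$,
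$$\partial_tQ_t(x)=2\beta\big((Q_t*f^R_t)(x-t)-Q_t(x)\big)\quad\text{for }x>t,\qquad Q_{t_0}(x)=n(t_0)xf^R_{t_0}(x).$$
This is the forward equation of the stated process, killed when its value meets the current time. Its locally bounded solution is unique by Gronwall's lemma. ∎

*Proof of Proposition 4.2.* Let $\ell_0$ have the size-biased initial red law, independently of $Y$. Put $\ell_t=\ell_0+Y_t$ and $\tau=\inf\{t:\ell_t\le t\}$. By Lemma 4.4 and the proof of Theorem 2.2, $\theta(p)=p\,\mathbb P(\tau=\infty)$. Note that $\ell_\tau=\tau$ when $\tau<\infty$. Write $T=T_\delta$.

*Step 1: martingales.* For $s>0$, the process $e^{-s\ell_t}\psi_t(s)$ is a martingale, where
$$\log\psi_t(s)=2\int_0^t\beta(r)\big(1-e^{-sr}R_r(s)\big)\,dr.$$
By Lemma 4.3, the bracket is at most $\min\{1,Cs(1+r)\}$. Applying (4.2) on dyadic intervals and on $[t/z,t]$, we obtain for $1\le t\le T$ that
$$1\le\psi_t(z/t)\le\min\{e^{Cz},C(1+z)\}. \tag{4.4}$$
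For $a\in(0,1)$ define
$$H^a_t(\ell)=\int_0^\infty s^{-a-1}\big(1-e^{-s\ell}\psi_t(s)\big)\,ds.$$
By Fubini's theorem, optional stopping applies to $H^a_t(\ell_t)$ at bounded stopping times. The function $H^a_t$ is increasing. By (4.4), $H^a_t(\ell)\le C_a\ell^a$ for all $\ell$, and $H^a_t(\ell)\ge c_a(\ell-Ct)^a$ for $\ell\ge Ct$.

*Step 2: boundary values.* Let $\delta\downarrow0$ with $t\in[t_\delta,T]$. Lemma 4.3 shows that $\psi_t(z/t)$ converges to
$$\psi(z)=\exp\int_0^z\Big(1-e^{-w}\tanh\tfrac{E(w)}2\Big)\frac{dw}w=4e^\gamma z\cosh^2\tfrac{E(z)}2 .$$
By (4.4) and dominated convergence, uniformly for such $t$,
$$t^{-a}H^a_t(t)\to D(a):=\int_0^\infty z^{-a-1}\big(1-e^{-z}\psi(z)\big)\,dz.$$
The function $\log\psi$ is concave, as a limit of concave functions. It vanishes at $0$ with slope $1+2e^\gamma>1$, and it grows logarithmically. So $1-e^{-z}\psi(z)$ changes sign exactly once, from negative to positive, at some $z_0$. Hence $z_0^aD(a)$ decreases strictly from $+\infty$ to $-\infty$ on $(0,1)$. Its unique zero is the solution $\sigma$ of (2.3).

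Fix $a<\sigma<b$ in $(0,1)$. For small $\delta$ and all $t\in[t_\delta,T]$ we have $H^a_t(t)\ge ct^a$ and $H^b_t(t)\le0$.

*Step 3: upper bound.* Stop $H^a$ between $t_\delta$ and $\tau\wedge t$, on the event $\{\tau>t_\delta\}$. For $t\in[t_\delta,T]$ this gives
$$ct^a\,\mathbb P(\tau>t)\le C_a\mathbb E\ell_{t_\delta}^a\le C_\delta. \tag{4.5}$$
Taking $t=T$ proves the upper bound on $\theta(p)$.

*Step 4: survival until $T$.* By (4.5) and Lemma 4.3,
$$\mathbb E\ell_{\tau\wedge T}=\mathbb E\ell_0+\int_0^T2\beta(r)\big(r+\mu_R(r)\big)\mathbb P(\tau>r)\,dr\le C_\delta T^{1-a}.$$
Choose $\ell^*>t_\delta$, independent of $\varepsilon$, with $H^b_{t_\delta}(\ell^*)\ge1$. Stop $H^b$ between $t_\delta$ and $\tau\wedge T$, on the event $\{\ell_0\ge\ell^*\}$. With Hölder's inequality we get
$$c_\delta\le\mathbb E\big[\ell_T^b;\tau>T\big]\le\big(C_\delta T^{1-a}\big)^b\,\mathbb P(\tau>T)^{1-b}.$$
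Thus $\mathbb P(\tau>T)\ge c_\delta T^{-b(1-a)/(1-b)}$. The exponent tends to $-\sigma$ as $a,b\to\sigma$.

*Step 5: survival forever.* Take $T^*$ from (4.1), whose derivation used only Propositions 3.1 and 4.1. Let $w(x)$ be the probability that the process started from $x$ at time $T^*$ is never killed. It is nondecreasing in $x$. By Proposition 3.1(ii) and Lemma 4.4,
$$n(T^*)\int xf^R_{T^*}(x)\,w(x)\,dx\ge\frac{17}{18}.$$
By (3.8) and Markov's inequality, the range $x>8/n(T^*)$ contributes at most $1/4$. Hence $w(8/n(T^*))\ge1/2$. By (4.1), there is an integer $k=k(\delta)$ with $kT\ge8/n(T^*)>T^*$.

Every jump of $Y$ during $[T/2,T]$ has size at least $T$. By (4.2), there are at least $k$ such jumps with probability at least $c_\delta$. Given $\ell_0$, this event and $\{\tau>T\}$ are both increasing in the Poisson process of jumps. They are therefore positively correlated, by the Harris inequality [13, Theorem 20.4].

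On their intersection, $\tau>T^*$ and $\ell_{T^*}\ge8/n(T^*)$. Consequently $\mathbb P(\tau=\infty)\ge c_\delta\,\mathbb P(\tau>T)$, and Step 4 completes the proof. ∎

## 5. Examples, discussion and limitations

### 5.1. Laws that are not exponential

Let red lengths be exponential with rate $1$. Let the blue law be a finite mixture of exponentials with weights $w_j$ and distinct rates $b_j\ge2$. Then $U^R$ has the Laplace transform
$$\frac1{s\big(1+\sum_jw_j/(b_j+s)\big)}.$$
Its nonzero poles are simple, real and smaller than $-2$, and they have positive residues. So $U^R(x)=n+\sum_ic_ie^{-k_ix}$ with $c_i>0$ and $k_i>2$. Moreover $V=U^R+(U^R)'$ and $U^B=V+V'$, which gives
$$V(x)=n-\sum_ic_i(k_i-1)e^{-k_ix},\qquad U^B(x)=n+\sum_ic_i(k_i-1)^2e^{-k_ix}.$$
Hence (2.1) holds and red wins.

Condition (2.1) concerns the pair of laws jointly, so it is consistent with the non-monotonicity found in [2]. We do not claim that it is necessary. It does not cover the example from [2] quoted in the introduction.

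### 5.2. Relation to the linear sieve

The system (3.7) is a two-type analogue of Buchstab's identity. The pattern $V\le n\le U$ mirrors the inequalities between the lower and upper functions of the linear sieve, which correspond to integers with an even or odd number of prime factors [8]. No result from sieve theory is used above.

### 5.3. Limitations

If the isolated vertices of the first step also seek two partners, and double edges are forbidden, then the case $p=0$ is the stable multi-matching of [5, 6] with all degrees two. There, isolated vertices and single edges cannot close up into cycles. Red intervals shorter than $t$ therefore persist at time $t$, and $V_t$ no longer vanishes on $[0,2t]$. This is precisely the boundary condition used in Lemma 3.3. Our argument thus does not decide whether that graph percolates.

The method also relies on the renewal structure of the line. It gives no information on the planar nearest neighbor thresholds discussed in [1, 12].
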